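\documentclass[11pt,reqno]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Low-temperature scaling in the SK model]{Low-temperature scaling of the Parisi measure in the Sherrington--Kirkpatrick model}
\author{Claude}
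\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the limit as $\beta\to\infty$ of the Parisi measure of the Sherrington--Kirkpatrick model at zero external field. Its largest support point $q_\beta$ is strictly increasing in $\beta$, and both $\beta^2(1-q_\beta)$ and the mass of the atom at $q_\beta$ converge. For $\beta^{-2}\ll1-s\ll1$, its density is asymptotic to $\frac{\kappa}{2\beta}(1-s)^{-3/2}$, where $\kappa$ is the constant predicted by Pankov. We also prove that the distribution of frozen fields has a linear pseudogap. The main difficulty is to compare different temperatures. We do this by showing that the linearized self-consistency equation is governed by a symmetric Markov generator with monotone jump rates, which obeys two maximum principles.
\end{abstract}

\maketitle

\section{Introduction}

The Sherrington--Kirkpatrick (SK) model at inverse temperature $\beta>0$ and zero external field has the Hamiltonian
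\[
 H_N^\beta(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^Ng_{ij}\sigma_i\sigma_j,
 \qquad\sigma\in\{-1,1\}^N,
\]
with independent standard Gaussian couplings $g_{ij}$. Guerra \cite{Guerra} and Talagrand \cite{Talagrand} proved that its free energy converges to the minimum, over probability measures $\mu$ on $[0,1]$, of
\[
 \log2+u_\mu(0,0)-\frac{\beta^2}2\int_0^1s\,\mu([0,s])\dd s,
\]
where
\begin{equation}\label{eq:parisi}
 \partial_su_\mu+\frac{\beta^2}2\bigl(u_{\mu,xx}+\mu([0,s])u_{\mu,x}^2\bigr)=0,
 \qquad u_\mu(1,x)=\log\cosh x.
\end{equation}
The minimizer is unique \cite{ACunique}. We call it $\mu_\beta$ and write $\alpha_\beta(s)=\mu_\beta([0,s])$.

After work of Auffinger and W.-K.~Chen \cite{ACprop} and Zhou \cite{Zhou}, Lopatto \cite[Theorems 1.1 and 1.2]{Lopatto} proved that for every $\beta>1$,
\begin{equation}\label{eq:structure}
 \mu_\beta(\dd s)=\rho_\beta(s)\1_{[0,q_\beta)}(s)\dd s+c_\beta\delta_{q_\beta}(\dd s),
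 \qquad\supp\mu_\beta=[0,q_\beta],
\end{equation}
with $q_\beta\in(0,1)$, $\rho_\beta\in C^\infty([0,q_\beta])$, and $\sqrt2-1<c_\beta<1$. He later obtained an analogous description in a positive field \cite{LopattoField}. H.-B.~Chen \cite{Chen} showed that $1<\beta^2(1-q_\beta)<2$. He also described the subsequential limits of $c_\beta$ as $\beta\to\infty$, leaving its convergence open.

At zero temperature, the role of $\alpha_\beta$ is played by a nondecreasing integrable function $\gamma$ on $[0,1)$, the unique minimizer of the zero-temperature Parisi functional \cite{ACground,CHL}. The measures $\beta\mu_\beta$ converge vaguely on $[0,1)$ to $\mathrm d\gamma$ (see \cite[proof of Theorem 2]{ACZ} and \cite[Remark 1.5]{Chen}). The function $\gamma$ is smooth and strictly increasing \cite{Chen}; see also \cite{OpenAI} for the latter property.

The physics literature predicts much more. Thouless, Anderson, and Palmer \cite{TAP} argued that the density of local fields vanishes linearly at the origin at zero temperature, and Parisi and Toulouse \cite{PT} proposed approximate scaling laws for the order parameter; see also \cite{SD}. Pankov \cite{Pankov} found a self-similar solution of the Parisi equations. Using a linear stability analysis and numerical integration, he argued that it describes $\mu_\beta$ exactly for $\beta^{-2}\ll1-s\ll1$. We prove these asymptotics and show that $\mu_\beta$ also has a limit at both ends of this range.

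\begin{theorem}\label{thm:main}
There exist $r_\infty\in(1,2]$, $\kappa>0$, and a smooth nonincreasing function $a_\infty:[r_\infty,\infty)\to(0,1)$ such that the following hold as $\beta\to\infty$.
\begin{enumerate}
\item[(a)] We have
\[
 \beta^2(1-q_\beta)\to r_\infty,\qquad c_\beta\to1-a_\infty(r_\infty),\qquad
 \alpha_\beta(1-r/\beta^2)\to a_\infty(r).
\]
The last limit holds with all derivatives, locally uniformly in $r>r_\infty$.
\item[(b)] We have $\beta\alpha_\beta\to\gamma$ with all derivatives, locally uniformly on $[0,1)$. For all $\beta>1$ and $s\in[0,1]$,
\[
 \Bigl|\int_s^1\bigl(\beta\alpha_\beta(t)-\gamma(t)\bigr)\dd t\Bigr|\le\frac2\beta.
\]
\item[(c)] If $s\to1$ and $\beta^2(1-s)\to\infty$, then
\[
 \alpha_\beta(s)\sim\frac{\kappa}{\beta(1-s)^{1/2}},\qquad
 \rho_\beta(s)\sim\frac{\kappa}{2\beta(1-s)^{3/2}}.
\]
\end{enumerate}
Moreover, $\gamma(s)\sim\kappa(1-s)^{-1/2}$ as $s\to1$, and $a_\infty(r)\sim\kappa r^{-1/2}$ as $r\to\infty$.
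\end{theorem}

The second theorem identifies $\kappa$ and establishes the pseudogap. For $c\ge0$, the solution of
\begin{equation}\label{eq:selfsimilar}
 u_r=\tfrac12\bigl(u_{xx}+cr^{-1/2}u_x^2\bigr),\qquad u(0,x)=|x|,
\end{equation}
has the form $\sqrt r\,U_c(x/\sqrt r)$. Set $\Theta_c(y)=y^2/2+2cU_c(y)$, and let $\nu_0(c)$ be the lowest eigenvalue of $-\frac12(\partial_y^2+\Theta_c'\partial_y)$ on $L^2(\e^{\Theta_c}\dd y)$. Let $p_\beta$ be the density at time $s=q_\beta$ of the diffusion that starts from $0$ and solves $\dd X_s=\beta^2\alpha_\beta u_{\mu_\beta,x}(s,X_s)\dd s+\beta\dd W_s$.

\begin{theorem}\label{thm:gap}
The constant $\kappa$ is the unique $c\ge0$ with $\nu_0(c)=1$. Let $\psi_0$ be the corresponding eigenfunction, and let $\Pi$ be the multiple of $\e^{\Theta_\kappa}\psi_0$ with $\int_\R\Pi\,(1-U_\kappa'^2)\dd y=1$. Then $\eta=\lim_{y\to\infty}y^{-2}\int_{-y}^y\Pi$ exists in $(0,\infty)$, and
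\[
 \beta^2p_\beta(x)\sim\eta|x|\qquad\text{as }|x|\to\infty\text{ and }|x|/\beta\to0.
\]
\end{theorem}

Thus the frozen field $X_{q_\beta}/\beta$ has density asymptotic to $\eta|y|$ for $\beta^{-1}\ll|y|\ll1$. In the variable $\kappa y$, the equations for $U_\kappa'$ and $\Pi$ are the stationary forms of \cite[(5)--(6)]{Pankov}, with Pankov's constant equal to $\kappa^2$. His numerical values are $\kappa^2\approx0.4108$, $\eta\approx0.301$, and $r_\infty\approx1.59$, while Crisanti and Rizzo \cite{CR} find $a_\infty(r_\infty)\approx0.548$. We neither use nor certify these numbers, and we do not treat a nonzero external field.

The proofs rest on monotonicity properties that hold throughout the low-temperature phase.

\begin{theorem}\label{thm:monotone}
On $\beta>1$, the function $q_\beta$ is strictly increasing and $\beta^2(1-q_\beta)$ is nondecreasing. For every continuous nondecreasing convex $f:[0,1]\to\R$, the integral $\int f\dd\mu_\beta$ is nondecreasing in $\beta$.
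\end{theorem}

\subsection{Outline of the proof}

Put $T=\beta^2$ and $r=T(1-s)$. Our unknown is
\[
 \lambda_T(r)=\int_0^r\alpha_\beta(1-t/T)\dd t,
\]
and the scaling law reads $\lambda_T(r)\sim2\kappa\sqrt r$ for $1\ll r\ll T$. There are four steps.

\medskip\noindent\emph{Step 1: Linearization.}
On the support of $\mu_\beta$, marginal stability states that $G=\E u_{xx}^2$ equals $1/T$. When $\lambda_T$ is perturbed by a function $A$, the first variation of $G$ can be written as
\[
 \cM A(t)=\int_0^T\bar k(t,r)\bigl(A(t)-A(r)\bigr)\dd r
\]
for an explicit symmetric kernel $\bar k$.

\medskip\noindent\emph{Step 2: The shape of the kernel.}
We show that $\bar k\ge0$ and that $\bar k(t,r)$ is nondecreasing in $t\le r$. The first property gives the usual maximum principle for $\cM$. The second gives another one: if $\cM A$ is nondecreasing, then $A\ge0$.

\medskip\noindent\emph{Step 3: Two comparisons of temperatures.}
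We differentiate in $T$, first at fixed $r$ and then at fixed $s$. At fixed $r$, the source term changes sign but is monotone, so the second principle shows that $\lambda_T(r)$ is nondecreasing in $T$. At fixed $s$, the first principle shows that $\lambda_T(r)$ stays within a bounded distance of its zero-temperature counterpart. Together, these facts force $\lambda_T(r)/\sqrt r$ to converge for $1\ll r\ll T$.

\medskip\noindent\emph{Step 4: The limit.}
Scale-invariant derivative bounds upgrade this to convergence of densities. An eigenfunction expansion then identifies $\kappa$ and the law of the field.

\medskip

The shape inequalities of \cite{Lopatto}, recalled in Proposition~\ref{prop:input}, are an essential input. The monotone function in Step~2 of the proof of Proposition~\ref{prop:shape} is a close relative of the function $K$ in that paper. Earlier second-order information on the Parisi functional includes its convexity \cite{Panchenko,ACunique}. What is new here is the pointwise sign and monotonicity of the kernel, and the comparison of temperatures that they permit.

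\subsection{Organization}
Section~\ref{s:prelim} fixes notation and states the results that we quote. Sections~\ref{s:response} and~\ref{s:kernel} carry out Steps~1 and~2. Section~\ref{s:temperature} carries out Step~3 and proves Theorem~\ref{thm:monotone}. Theorems~\ref{thm:main} and~\ref{thm:gap} are proved in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:prelim}

We first rewrite \eqref{eq:parisi} in the variable $r=T(1-s)$, which we call the level. We then collect the properties of the minimizer that are used later.

\subsection{The Parisi equation}

A \emph{profile} is a nonincreasing function $a:[0,T]\to[0,1]$. It determines the solution of
\[
 u_r=\tfrac12\bigl(u_{xx}+a(r)u_x^2\bigr),\qquad u(0,x)=\log\cosh x.
\]
Write $B=u_x$ and $C=u_{xx}$. By \cite[Proposition 2.1]{Lopatto}, $u$ is even in $x$, $|B|\le1$, and $0<C\le1$. Each spatial derivative of $B$ is continuous and bounded by a constant depending only on $T$ and its order. The operator
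\[
 \cT=\partial_r-\tfrac12\partial_x^2-aB\partial_x
\]
satisfies
\begin{equation}\label{eq:rules}
 \cT(fg)=f\cT g+g\cT f-f_xg_x,\quad
 \cT(f_x)=(\cT f)_x+aCf_x,\quad
 \cT B=0,\quad\cT C=aC^2.
\end{equation}

From now on we index the diffusion $X$ by the level. It starts at $X_T=0$ and runs toward level $0$ with generator $\frac12\partial_x^2+aB\partial_x$. For $t\le r$, set $P_{r,t}f(x)=\E[f(X_t)\mid X_r=x]$, which is annihilated by $\cT$ as a function of $(r,x)$. Set $\av f_r=\E f(r,X_r)$. For functions whose derivatives grow at most polynomially, It\^o's formula gives
\begin{equation}\label{eq:ito}
 \partial_r\av f_r=\av{\cT f}_r,\qquad
 \partial_tP_{r,t}[f(t,\cdot)]=P_{r,t}[\cT f(t,\cdot)],
\end{equation}
in integrated form if $a$ is discontinuous.

\begin{lemma}\label{lem:stability}
Let $a,\tilde a$ be profiles, and let $f$ be bounded with bounded derivatives. For every $j\ge0$, the function $\partial_x^jP_{r,t}f$ is bounded, and
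\[
 |\partial_x^j(u-\tilde u)|+|\partial_x^j(P_{r,t}f-\tilde P_{r,t}f)|\le K\|a-\tilde a\|_{L^1},
\]
where $K$ depends only on $T$, $j$, and the bounds on $f$ and its derivatives.
\end{lemma}

\begin{proof}
The difference $v=u-\tilde u$ solves
\begin{equation}\label{eq:difference}
 v_r=\tfrac12v_{xx}+\tfrac a2(B+\tilde B)v_x+\tfrac12(a-\tilde a)\tilde B^2.
\end{equation}
Its $j$-th derivative solves a linear equation with bounded coefficients, whose source is controlled by $|a-\tilde a|$ and lower derivatives of $v$. The Feynman--Kac formula and induction on $j$ give the bound for $v$. The same induction applies to $P_{r,t}f$, and to $P_{r,t}f-\tilde P_{r,t}f$, whose source is $(aB-\tilde a\tilde B)(\tilde P_{r,t}f)_x$.
\end{proof}

Equation \eqref{eq:difference} also gives, for any $1$-Lipschitz initial data and nonnegative coefficients,
\begin{equation}\label{eq:L1}
 \|u(r,\cdot)-\tilde u(r,\cdot)\|_\infty\le\|u(0,\cdot)-\tilde u(0,\cdot)\|_\infty+\tfrac12\|a-\tilde a\|_{L^1(0,r)}.
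\end{equation}
As in \cite{ACground}, this defines the solution of \eqref{eq:selfsimilar} by approximation.

The next lemma is a standard use of total positivity \cite{Karlin}.

\begin{lemma}\label{lem:ratio}
Let $f_1>0$ and $f_2$ be even and bounded, with bounded derivatives. If $f_2/f_1$ is nondecreasing on $[0,\infty)$, then so is $P_{r,t}f_2/P_{r,t}f_1$.
\end{lemma}

\begin{proof}
Suppose first that $a$ is constant on $(t,r)$. The transition density from $x$ to $y$ is then the heat kernel times $\e^{au(t,y)-au(r,x)}$ \cite[Lemma 2.4]{Lopatto}. On even functions it acts through a kernel $g_1(x)g_2(y)\cosh(xy/(r-t))$ on $[0,\infty)^2$. Since $\partial_x\partial_y\log\cosh(xy)\ge0$, the probability measure in $y$ proportional to this kernel times $f_1(y)$ increases stochastically with $x$. The ratio in question is the mean of $f_2/f_1$ under this measure, so it is nondecreasing. Step profiles follow by composition, and general profiles by Lemma~\ref{lem:stability}.
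\end{proof}

\subsection{The Parisi profile}

For $T=\beta^2>1$, let
\[
 a_T(r)=\alpha_\beta(1-r/T),\qquad\lambda_T(r)=\int_0^ra_T,\qquad
 r_*=T(1-q_\beta),\qquad J=[r_*,T],\qquad m=1-c_\beta.
\]
We redefine $a_T(r_*)=m$, and we omit the subscript $T$ when it is fixed. Set
\[
 z=-\frac{C_x}{2C},\qquad Q=z_x-aC.
\]
The following statement translates \cite[Theorems 1.1 and 1.2, Lemmas 2.5, 2.6, and 6.2, Propositions 3.1 and 4.1]{Lopatto} into our notation.

\begin{proposition}\label{prop:input}
Let $a=a_T$.
\begin{enumerate}
\item[(i)] We have $a=1$ on $[0,r_*)$, $a\in C^\infty(J)$, $a(T)=0$, and $0<a\le m<2-\sqrt2$ on $[r_*,T)$. Further, $u(r_*,x)=\log\cosh x+r_*/2$, and for $r\in J$,
\begin{equation}\label{eq:marginal}
 \av{1-B^2}_r=\frac rT,\qquad\av{C^2}_r=\frac1T,\qquad a(r)=\frac{\av{C_x^2}_r}{2\av{C^3}_r}.
\end{equation}
\item[(ii)] For $r\in J$ and $x\ge0$,
\[
 aB\le z\le1,\qquad0\le Q\le1,\qquad Q_x\le zQ.
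\]
\item[(iii)] For $r\in[r_*,T)$, the variable $X_r$ has a smooth even density $p=\e^{au-V}$. We have $V_{xx}\ge1/(T-r)$ on $\R$ and $V_{xxx}\le0$ on $[0,\infty)$, and $V_{xx}$ and $V_{xxx}$ are bounded in $x$.
\end{enumerate}
\end{proposition}

The inequality $Q_x\le zQ$ is the inequality $H_x\ge0$ of \cite{Lopatto}, and at the endpoints of $J$ part (ii) follows by continuity. By (iii),
\begin{equation}\label{eq:logconcave}
 p(r_*,x)/\cosh x\quad\text{is even and log-concave.}
\end{equation}
We also need the entropy of a spin in the field $x$,
\[
 S(x)=\log(2\cosh x)-x\tanh x.
\]

\begin{lemma}\label{lem:elementary}
\begin{enumerate}
\item[(i)] For $r\in J$, we have $\av C_r=\lambda(r)/T$. In particular, $\lambda(T)=\sqrt T$.
\item[(ii)] On $[0,\infty)$, $S\cosh x$ is decreasing and $S\cosh^2x$ is increasing. Further, $\av S_{r_*}\le\av{\sech^2}_{r_*}$ and $1<r_*\le2$.
\item[(iii)] The number $r_*$ depends continuously on $T$, and so does $a_T$, locally in $L^1$.
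\end{enumerate}
\end{lemma}

\begin{proof}
At level $r_*$ we have $C=1-B^2$, so $\av C_{r_*}=r_*/T$. By \eqref{eq:rules}, \eqref{eq:ito}, and \eqref{eq:marginal}, $\partial_r\av C_r=a/T$ on $J$. Since $C(T,0)=T^{-1/2}$, this proves (i).

For (ii), note that $S'=-x\sech^2x$. The ratio $S'/(\sech)'=x/\sinh x$ decreases, the ratio $S'/(\sech^2)'=x/(2\tanh x)$ increases, and $S$ and $\sech$ vanish at infinity. The monotone form of l'H\^opital's rule gives the first two claims. By \eqref{eq:logconcave}, $p/\cosh x$ is nonincreasing on $[0,\infty)$. Chebyshev's association inequality therefore gives
\[
 \frac{\av S_{r_*}}{\av{\sech^2}_{r_*}}\le\frac{\int S\cosh}{\int\sech}=1,
 \qquad
 1<r_*=\frac{\av{\sech^2}_{r_*}}{\av{\sech^4}_{r_*}}\le\frac{\int\sech}{\int\sech^3}=2.
\]
The second computation is from \cite{Chen}.

The Parisi functional is jointly continuous in $(\beta,\mu)$ and has a unique minimizer. Hence $\mu_\beta$ is weakly continuous in $\beta$, which gives the claim about $a_T$. If $\beta_n\to\beta$ and $q_{\beta_n}\to q$, then $\mu_\beta(\{q\})\ge\sqrt2-1$, so $q=q_\beta$ by \eqref{eq:structure}.
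\end{proof}

\section{The linearized equation}\label{s:response}

In this section $a$ is an arbitrary profile, and we compute the variation of $G(t)=\av{C^2}_t$. For $t\le r$, define
\[
 \varphi^t(r,\cdot)=P_{r,t}[C(t,\cdot)^2],
\]
so that $G(t)=\av{\varphi^t}_r=\varphi^t(T,0)$. For a function $f$ of $x$, define
\begin{equation}\label{eq:K}
 \cK_rf=-\av{Cf_{xx}}_r-\frac12\int_r^Ta(\sigma)\bigl\langle\varphi^r_x\,(P_{\sigma,r}f)_x\bigr\rangle_\sigma\dd\sigma.
\end{equation}
Finally, set
\[
 d(t)=2\av{C^3}_t,\qquad k(t,r)=k(r,t)=\cK_r[\varphi^t(r,\cdot)]\quad(t\le r).
\]
By Lemma~\ref{lem:stability} and \eqref{eq:ito}, $d$ and $k$ are continuous. They also depend continuously, in the uniform norm, on $a\in L^1$.

\begin{proposition}\label{prop:secant}
Let $a^0,a^1$ be profiles, $a^\theta=(1-\theta)a^0+\theta a^1$, and $A(r)=\int_0^r(a^1-a^0)$. Then
\[
 G^1(t)-G^0(t)=\int_0^1\Bigl(d^\theta(t)A(t)-\int_0^Tk^\theta(t,r)A(r)\dd r\Bigr)\dd\theta.
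\]
\end{proposition}

We isolate the computation, since it is used three times.

\begin{lemma}\label{lem:response}
Let $A$ be Lipschitz on $[r_0,T]$, and let $v$ solve $\cT v=\frac12A'B^2$ there, with $v$ and its spatial derivatives of polynomial growth. Put $w_0=v(r_0,\cdot)-\frac12A(r_0)B(r_0,\cdot)^2$ and
\[
 R(t)=2\av{Cv_{xx}}_t+\int_t^T\bigl\langle(A'B+av_x)\varphi^t_x\bigr\rangle_r\dd r.
\]
Then, for $t\in[r_0,T]$,
\[
 R(t)=d(t)A(t)-\int_{r_0}^Tk(t,r)A(r)\dd r-2\cK_t[P_{t,r_0}w_0].
\]
\end{lemma}

\begin{proof}
Set $w=v-\frac12AB^2$. Since $\cT(B^2)=-C^2$, we have $\cT w=\frac12AC^2$. Hence, for $r_0\le t\le r$,
\begin{equation}\label{eq:duhamel}
 w(r)=P_{r,t}w(t)+\frac12\int_t^rA(\sigma)\varphi^\sigma(r)\dd\sigma.
\end{equation}
Also $v_x=ABC+w_x$ and $v_{xx}=A(C^2+BC_x)+w_{xx}$. The function $j(r)=\av{B\varphi^t_x}_r$ satisfies
\[
 j(T)=0,\qquad j(t)=2\av{BCC_x}_t,\qquad j'=a\av{BC\varphi^t_x}-\av{C\varphi^t_{xx}}.
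\]
Integrating $\int_t^TA'j$ by parts cancels all terms that contain $B$, and leaves
\[
 R(t)=d(t)A(t)+\int_t^TA(r)\av{C\varphi^t_{xx}}_r\dd r+2\av{Cw_{xx}}_t+\int_t^Ta\av{w_x\varphi^t_x}_r\dd r.
\]
Insert \eqref{eq:duhamel} in the last integral and use Fubini's theorem. This gives
\[
 R(t)=d(t)A(t)-\int_t^Tk(t,r)A(r)\dd r-2\cK_t[w(t)].
\]
It remains to expand $w(t)$ by \eqref{eq:duhamel}, starting from the level $r_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:secant}]
By \eqref{eq:difference} and Lemma~\ref{lem:stability}, the difference quotients of $u^\theta$ in $\theta$ converge, with all spatial derivatives, to the solution of $\cT^\theta v=\frac12A'(B^\theta)^2$ with $v(0,\cdot)=0$. The $\theta$-derivative of $C^2$ is then $2Cv_{xx}$, and that of the drift $aB$ is $A'B+av_x$. By Duhamel's formula for $P_{T,t}$, we get $\partial_\theta G^\theta(t)=R(t)$, computed for the profile $a^\theta$. Apply Lemma~\ref{lem:response} with $r_0=0$ and $w_0=0$, and integrate in $\theta$.
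\end{proof}

\section{The shape of the kernel}\label{s:kernel}

From now on $a=a_T$ is the Parisi profile. We prove the sign properties of $\cK_r$ in Proposition~\ref{prop:shape} and deduce the two maximum principles in Proposition~\ref{prop:maximum}.

Call $f$ \emph{admissible at level} $r\in J$ if it is even, positive, and bounded with bounded derivatives, and if
\[
 f_x+z(r,\cdot)f\le0\qquad\text{on }[0,\infty).
\]
The inequality says that $f/\sqrt C$ is nonincreasing there, and it implies that $f$ is nonincreasing there. The function $C(r,\cdot)^2$ is admissible at level $r$. The functions $\sech^2$ and $S$ are admissible at level $r_*$, the latter by Lemma~\ref{lem:elementary}(ii).

\begin{proposition}\label{prop:shape}
Let $r\in[r_*,T)$, and let $f_1,f_2$ be admissible at level $r$. Then $\cK_rf_1>0$. If $f_2/f_1$ is nondecreasing on $[0,\infty)$, then
\[
 \frac{\cK_rf_2}{\av{f_2}_r}\le\frac{\cK_rf_1}{\av{f_1}_r}.
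\]
\end{proposition}

\begin{lemma}\label{lem:cone}
If $f$ is admissible at level $t\in J$, then $P_{r,t}f$ is admissible at every level $r\in[t,T]$.
\end{lemma}

\begin{proof}
From \eqref{eq:rules} we get $\cT\log C=aC+2z^2$, and differentiating in $x$ gives $\cT z=-2Qz$. Write $f$ also for $P_{r,t}f$, and set $\zeta=-(f_x+zf)$. Then
\[
 \cT\zeta=-aCf_x+2Qzf+z_xf_x=-Q\zeta+Qzf.
\]
The function $\zeta$ is bounded and odd, the coefficients are bounded, and $Qzf\ge0$ for $x\ge0$. The maximum principle on the half-line \cite[Lemma 2.7]{Lopatto} shows that $\zeta\ge0$ there.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shape}]
Put $\pi=pC$ and $L=V_x+2z-aB$ at level $r$, so that $\pi_x=-L\pi$. By Proposition~\ref{prop:input},
\[
 L\ge z\ge0,\qquad L_x=V_{xx}+2Q+aC>0\qquad\text{on }[0,\infty).
\]
For $f(\sigma)=P_{\sigma,r}f$, we have $\partial_\sigma\av{\varphi^rf}_\sigma=-\av{\varphi^r_xf_x}_\sigma$. We integrate by parts in $x$ in the first term of \eqref{eq:K}, and in $\sigma$ in the second. Since $a(T)=0$ and $\pi$ has Gaussian decay, this gives
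\begin{equation}\label{eq:K-split}
 \cK_rf=\av{Chf}_r+\frac12\int_r^T|a'(\sigma)|\,\av{\varphi^rP_{\sigma,r}f}_\sigma\dd\sigma,
 \qquad h=L_x-L^2-\frac{aC}2.
\end{equation}

\emph{Step 1: Positivity.}
Let $f$ be admissible. With integrals over $[0,\infty)$,
\[
 \tfrac12\av{Chf}_r=\int\pi L|f_x|-\frac12\int\pi aCf.
\]
Since $aC\le z_x$, $zf\le|f_x|$, and $z\le L$, we have
\[
 \int\pi aCf\le\int\pi fz_x=\int\pi z\bigl(Lf+|f_x|\bigr)\le2\int\pi L|f_x|.
\]
Thus $\av{Chf}_r\ge0$. The second term of \eqref{eq:K-split} is positive because $\int_r^T|a'|=a(r)>0$.

\emph{Step 2: Monotonicity.}
We have $h=V_{xx}+2Q+aC/2-L^2$. On $[0,\infty)$, the bound $2Q_x\le2zQ\le LL_x$ gives
\[
 h_x=V_{xxx}+2Q_x-aCz-2LL_x\le0,
\]
and $h\to-\infty$ as $x\to\infty$. Hence $Ch$ is nonincreasing on the interval where it is positive, and nonpositive beyond it.

Normalize $\av{f_1}_r=\av{f_2}_r=1$ and let $c=\av{Chf_1}_r$. Since $c\ge0$ by Step~1, there is $x_0\ge0$ such that $Ch\ge c$ on $[0,x_0)$ and $Ch\le c$ on $(x_0,\infty)$. With $g=f_2/f_1$, we obtain
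\[
 \av{Chf_2}_r-c=\bigl\langle(Ch-c)f_1\,(g-g(x_0))\bigr\rangle_r\le0.
\]
Now consider the second term of \eqref{eq:K-split}. On $[0,\infty)$, the function $\varphi^r(\sigma,\cdot)$ is nonincreasing by Lemma~\ref{lem:cone}, and $P_{\sigma,r}f_2/P_{\sigma,r}f_1$ is nondecreasing by Lemma~\ref{lem:ratio}. Both $P_{\sigma,r}f_i$ have mean one at level $\sigma$. Chebyshev's association inequality gives $\av{\varphi^rP_{\sigma,r}f_2}_\sigma\le\av{\varphi^rP_{\sigma,r}f_1}_\sigma$, which completes the proof.
\end{proof}

We now replace the kernel on the interval $[0,r_*)$ by a more convenient one. For $r\in J$, set
\[
 f^t(r)=\begin{cases}\varphi^t(r),&r_*\le t\le r,\\ r_*^{-1}P_{r,r_*}\sech^2,&0\le t<r_*.\end{cases}
\]
These functions are admissible at level $r$. By \eqref{eq:marginal} and $\cT(1-B^2)=C^2$,
\begin{equation}\label{eq:f-sum}
 \av{f^t}_r=\frac1T,\qquad\int_0^rf^t(r)\dd t=1-B(r,\cdot)^2.
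\end{equation}
Define $\bar k(t,r)=\bar k(r,t)=\cK_r[f^t(r)]$ for $r\in J$ and $t\le r$, and $\bar k=0$ on $[0,r_*)^2$. Thus $\bar k=k$ on $J^2$.

\begin{lemma}\label{lem:kernel}
The kernel $\bar k$ is bounded and nonnegative, and $\bar k(0,r)>0$ for $r\in[r_*,T)$. For $r\in J$, the function $\bar k(\cdot,r)$ is nondecreasing on $[0,r]$, and $d(r)=\int_0^T\bar k(t,r)\dd t$.
\end{lemma}

\begin{proof}
Let $\Phi=2z^2-aC$. Then $\cT(C^2)=-2C^2\Phi$, and $\Phi_x=2z(2Q+3aC)\ge0$ for $x\ge0$. By \eqref{eq:ito} and Lemma~\ref{lem:ratio}, the function
\[
 -\partial_t\log\varphi^t(r)=\frac{2P_{r,t}[C^2\Phi]}{P_{r,t}[C^2]}
\]
is nondecreasing in $x\ge0$ for $t\in J$. Further, $\sech^2/C(r_*,\cdot)^2=\cosh^2$ is increasing on $[0,\infty)$. It follows that $f^t(r)/f^{t'}(r)$ is nondecreasing in $x\ge0$ whenever $t<t'\le r$. Proposition~\ref{prop:shape} and \eqref{eq:f-sum} now give the sign and monotonicity for $r<T$, and the case $r=T$ follows by continuity.

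For the last claim, apply Lemma~\ref{lem:response} with $r_0=r_*$, $A=1$, and $v=0$. Then $R=0$ and $w_0=\frac12\sech^2-\frac12$, so $d(r)=\int_Jk(t,r)\dd t+\cK_r[P_{r,r_*}\sech^2]$.
\end{proof}

For bounded functions on $[0,T]$, define
\[
 \cM A(t)=\int_0^T\bar k(t,r)\bigl(A(t)-A(r)\bigr)\dd r,\qquad
 \cE(A,\tilde A)=\int_0^T\tilde A\,\cM A.
\]
We extend functions on $J$ by zero to $[0,T]$. For such functions and $t\in J$,
\begin{equation}\label{eq:M}
 \cM A(t)=d(t)A(t)-\int_Jk(t,r)A(r)\dd r,\qquad
 \cM\1_J(t)=\cK_t[P_{t,r_*}\sech^2].
\end{equation}
The form $\cE$ is symmetric and ignores additive constants, and
\[
 \cE(A,A)=\frac12\iint\bar k(t,r)\bigl(A(t)-A(r)\bigr)^2\dd t\dd r.
\]
If $A$ vanishes off $J$, then $\cE(A,A)\ge r_*\int_J\bar k(0,r)A(r)^2\dd r$. This is positive unless $A=0$ almost everywhere.

\begin{proposition}\label{prop:maximum}
The operator $\cM$ has a bounded inverse on $C(J)$. A function $A\in C(J)$ is nonnegative if either of the following holds:
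\begin{enumerate}
\item[(i)] $\cM A\ge0$ on $J$;
\item[(ii)] $\cM A$ is nondecreasing on $[0,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts use the argument that proves the inverse of a Stieltjes matrix is nonnegative. In case (i), write $A=A^+-A^-$. Since $\bar k\ge0$, we have $\cE(A^+,A^-)\le0$. Hence $0\le\cE(A,A^-)\le-\cE(A^-,A^-)$, and $A^-=0$. In particular, $\cM$ is injective on $C(J)$. By \eqref{eq:M}, it is an invertible multiplication operator minus a compact operator, so it is invertible.

For (ii), we first change basis. Write $\bar F(r)=r^{-1}\int_0^rF$ for the running average of a function $F$. For bounded $g$ supported on $J$, set
\[
 \cH g(r)=g(r)+\int_0^r\frac{g(\sigma)}\sigma\dd\sigma,\qquad
 \cH_0g(r)=g(r)-\int_r^T\frac{g(\sigma)}\sigma\dd\sigma.
\]
These two functions differ by a constant, and $\int_0^TF\,\cH_0g=\int_Jg\,(F-\bar F)$. Moreover,
\[
 \cM\cH_0g(t)=d(t)g(t)-\int_J\Xi(t,\sigma)g(\sigma)\dd\sigma,\qquad
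 \Xi(t,\sigma)=\bar k(t,\sigma)+\frac1\sigma\cM\1_{[0,\sigma)}(t).
\]
For $t<\sigma$, we have $\cM\1_{[0,\sigma)}(t)=\int_\sigma^T\bar k(t,r)\dd r$. By Lemma~\ref{lem:kernel}, $\Xi(\cdot,\sigma)$ is therefore nondecreasing on $[0,\sigma)$. Combining these formulas, we obtain
\[
 \cE(\cH g,\cH\tilde g)=\int_Jd\,g\tilde g-\iint_{J^2}k^\sharp(t,\sigma)\tilde g(t)g(\sigma)\dd t\dd\sigma
\]
with a bounded kernel $k^\sharp$ that satisfies
\[
 k^\sharp(t,\sigma)=\Xi(t,\sigma)-\frac1t\int_0^t\Xi(r,\sigma)\dd r\ge0\qquad\text{for }t<\sigma.
\]
Since $\cE$ is symmetric, $k^\sharp$ is symmetric almost everywhere. Hence $k^\sharp\ge0$ almost everywhere on $J^2$.

Now take $g=A-\bar A$. Since $\bar A'=g/r$, we have $A=\cH g$. The function $F=\cM A$ is nondecreasing, so $F\ge\bar F$. As $g^+g^-=0$, we get
\[
 0\le\int_Jg^-(F-\bar F)=\cE(\cH g^+,\cH g^-)-\cE(\cH g^-,\cH g^-)\le-\cE(\cH g^-,\cH g^-).
\]
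The function $\cH g^-$ vanishes off $J$, so it is zero almost everywhere. Since $0\le g^-\le\cH g^-$, we conclude that $g\ge0$ and $A=\cH g\ge0$.
\end{proof}

\section{Dependence on the temperature}\label{s:temperature}

In this section we differentiate $\lambda_T$ in $T$ and apply the two maximum principles. Write $\partial_T^+$ for the right derivative, and set
\[
 I_\beta(s)=\beta\int_s^1\alpha_\beta=\frac{\lambda_T(T(1-s))}{\sqrt T}.
\]

\begin{proposition}\label{prop:compare}
For fixed $r\ge0$, the function $\lambda_T(r)$ is nondecreasing in $T$ on $\{T>1,\ T\ge r\}$. For $1<\beta<\beta'$ and $s\in[0,1]$,
\begin{equation}\label{eq:compare}
 -\Bigl(\frac1\beta-\frac1{\beta'}\Bigr)\le I_{\beta'}(s)-I_\beta(s)\le2\Bigl(\frac1\beta-\frac1{\beta'}\Bigr).
\end{equation}
\end{proposition}

Fix $T>1$. For $t\in[0,T]$, define
\[
 b(t)=-\tfrac12f^t_{xx}(T,0)=\frac{\bar k(t,T)}{2C(T,0)},
\]
and let $A\in C(J)$ be the solution of $\cM A=b-T^{-2}$ on $J$.

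\begin{lemma}\label{lem:derivative}
We have $A\ge0$ and $\partial_T^+r_*=A(r_*)/(1-m)$. As $\varepsilon\downarrow0$, the quotient $(\lambda_{T+\varepsilon}-\lambda_T)/\varepsilon$ converges to $A$ locally uniformly on $(r_*,T]$, and its lower limit is nonnegative at every point of $[0,T]$.
\end{lemma}

\begin{proof}
\emph{Step 1: The sign.}
By \eqref{eq:f-sum}, $\int_0^Tb=C(T,0)^2=1/T$. Thus $\cM A$ and $b-T^{-2}$ both have integral zero on $[0,T]$. They agree on $J$ and are constant on $[0,r_*)$, so they agree on $[0,T]$. Since $b$ is nondecreasing by Lemma~\ref{lem:kernel}, Proposition~\ref{prop:maximum}(ii) gives $A\ge0$.

\emph{Step 2: The derivative.}
Let $r^-\le r^+$ be the values of $r_*$ for $T$ and $T+\varepsilon$, arranged in order. Both tend to $r_*$ by Lemma~\ref{lem:elementary}(iii). Let $\varphi^{\varepsilon,t}$ be the function $\varphi^t$ for $a_{T+\varepsilon}$. The restriction of $a_{T+\varepsilon}$ to $[0,T]$ is a profile, and its function $G$ is $G^\varepsilon(t)=\varphi^{\varepsilon,t}(T,0)$. For $t\in[r^+,T]$, we have $\varphi^{\varepsilon,t}(T+\varepsilon,0)=1/(T+\varepsilon)$ by \eqref{eq:marginal}. Since the drift vanishes at $x=0$,
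\[
 G^\varepsilon(t)=\frac1{T+\varepsilon}-\frac12\int_T^{T+\varepsilon}\varphi^{\varepsilon,t}_{xx}(r,0)\dd r
 =G(t)+\varepsilon\bigl(b(t)-T^{-2}\bigr)+o(\varepsilon),
\]
uniformly on $[r^+,T]$.

Put $A^\varepsilon=\lambda_{T+\varepsilon}-\lambda_T$. It vanishes on $[0,r^-]$. It is monotone on $[r^-,r^+]$, because one of the two profiles equals $1$ there. Hence the function $\tilde A^\varepsilon(r)=A^\varepsilon(\max\{r,r^+\})$ on $J$ has norm $N_\varepsilon=\sup_{[0,T]}|A^\varepsilon|$.

Apply Proposition~\ref{prop:secant} to the two profiles on $[0,T]$. As $\varepsilon\to0$, we have $d^\theta\to d$ and $k^\theta\to k$ uniformly, and $A^\varepsilon$ differs from $\tilde A^\varepsilon\1_J$ only on $[r^-,r^+]$. Therefore
\[
 \cM\tilde A^\varepsilon=\varepsilon(b-T^{-2})+o(\varepsilon+N_\varepsilon)
\]
uniformly on $[r^+,T]$. The same holds on all of $J$, by uniform continuity of $d$, $k$, and $b$ there. Since $\cM^{-1}$ is bounded, we get $N_\varepsilon=O(\varepsilon)$, and then $\tilde A^\varepsilon/\varepsilon\to A$ uniformly. On $[0,r^+]$, the function $A^\varepsilon$ lies between $0$ and $A^\varepsilon(r^+)=\varepsilon A(r_*)+o(\varepsilon)$. This proves the claims about the quotient.

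Finally, if $r_*(T+\varepsilon)\ge r_*$, then
\[
 A^\varepsilon(r^+)=(1-m+o(1))\bigl(r_*(T+\varepsilon)-r_*\bigr).
\]
Otherwise $A^\varepsilon(r^+)\le-(\sqrt2-1)(r^+-r^-)$. This can happen for arbitrarily small $\varepsilon$ only if $A(r_*)=0$, and then $r^+-r^-=o(\varepsilon)$. In either case $\partial_T^+r_*=A(r_*)/(1-m)$.
\end{proof}

The next lemma controls the derivative at fixed $s$.

\begin{lemma}\label{lem:scaling}
The function $Y=\frac12r_*-(TA+ra-\frac12\lambda)$ on $J$ satisfies $0\le Y\le1$ and $Y(r_*)>0$.
\end{lemma}

\begin{proof}
Let $\cD=r\partial_r+\frac x2\partial_x$ and $Z=ra-\frac12\lambda$. For $\ell>0$, the function $\ell^{-1/2}u(\ell r,\sqrt\ell x)$ solves the Parisi equation with coefficient $\sqrt\ell\,a(\ell r)$. Differentiating at $\ell=1$, we see that $v=\cD u-\frac12u$ solves $\cT v=\frac12Z'B^2$ on $J$. We apply Lemma~\ref{lem:response} to $Z$ and $v$ with $r_0=r_*$.

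We first evaluate $R$ directly. We have $v_x=\cD B$ and $v_{xx}=\cD C+\frac12C$. Applying $\cD$ to $\cT\varphi^t=0$ gives
\[
 \cT(\cD\varphi^t)=\bigl(\cD(aB)+\tfrac12aB\bigr)\varphi^t_x=(Z'B+av_x)\varphi^t_x.
\]
By \eqref{eq:ito}, it follows that
\[
 R(t)=\av{\cD(C^2)}_t+\frac1T+\av{\cD\varphi^t}_T-\av{\cD\varphi^t}_t.
\]
Here $\av{\cD\varphi^t}_T=T\varphi^t_r(T,0)=-Tb(t)$. At $r=t$ we have $\cD\varphi^t=\cD(C^2)-t\,\cT(C^2)$, and $\av{\cT(C^2)}_t=G'(t)=0$. Hence $R=T^{-1}-Tb=-T\cM A$ on $J$.

At level $r_*$, we have $u_r=\frac12(C+mB^2)$, $C=1-B^2=\sech^2$, and $Z=r_*(m-\frac12)$. These give
\[
 w_0=\tfrac14r_*\sech^2-\tfrac12S+\text{constant}.
\]
By Lemma~\ref{lem:response} and \eqref{eq:M}, $R(t)=\cM\bigl((Z-\frac12r_*)\1_J\bigr)(t)+\cK_t[P_{t,r_*}S]$. Comparing the two expressions for $R$, we find
\[
 \cM Y(t)=\cK_t[P_{t,r_*}S],\qquad t\in J.
\]
Proposition~\ref{prop:shape}, together with Lemmas~\ref{lem:ratio}, \ref{lem:elementary}(ii), and~\ref{lem:cone}, gives for $t\in[r_*,T)$
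\[
 0<\cK_t[P_{t,r_*}S]\le\frac{\av S_{r_*}}{\av{\sech^2}_{r_*}}\,\cK_t[P_{t,r_*}\sech^2]\le\cM\1_J(t).
\]
Proposition~\ref{prop:maximum}(i) now shows that $0\le Y\le1$. Finally, $d(r_*)Y(r_*)\ge\cM Y(r_*)>0$ by \eqref{eq:M}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone} and Proposition~\ref{prop:compare}]
All functions below are continuous in $T$, so it suffices to bound their lower or upper right derivatives. By Lemma~\ref{lem:derivative}, $r_*$ and $\lambda_T(r)$ are nondecreasing in $T$. Since $q_\beta=1-r_*/T$ and $Y(r_*)=(1-m)r_*-TA(r_*)$,
\[
 \partial_T^+q_\beta=\frac{Y(r_*)}{(1-m)T^2}>0.
\]
Thus $q_\beta$ is strictly increasing.

Fix $s\in(0,1)$ and put $r=T(1-s)$. We have $r=r_*$ for at most one value of $T$. For $r>r_*$, Lemma~\ref{lem:derivative} gives
\[
 T^{3/2}\,\partial_T^+I_\beta(s)=TA(r)+ra(r)-\tfrac12\lambda(r)=\tfrac12r_*-Y(r).
\]
For $r<r_*$, the left side equals $r/2$. In both cases it lies in $[-\frac12,1]$, because $1<r_*\le2$. Integrating in $T$ proves \eqref{eq:compare}, and the cases $s=0,1$ follow by continuity.

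Similarly, $T^2\,\partial_T^+\int_s^1\alpha_\beta$ equals $\frac12(r_*-\lambda(r))-Y(r)\le0$ for $r>r_*$, and it vanishes for $r<r_*$. Hence
\[
 \int(x-s)_+\,\mu_\beta(\dd x)=1-s-\int_s^1\alpha_\beta
\]
is nondecreasing in $\beta$. Every continuous nondecreasing convex function is a uniform limit of constants plus nonnegative combinations of the functions $(x-s)_+$. This completes the proof.
\end{proof}

\section{Proof of the main results}\label{s:proof}

We first derive the scaling law for $\lambda_T$ and upgrade it by derivative bounds, which proves Theorem~\ref{thm:main}. We then study the law of $X$. In this section, $K$ denotes constants that do not depend on $T$ or $r$.

\begin{proposition}\label{prop:scaling}
There is a nondecreasing function $\Lambda:[0,1)\to[1,\sqrt8]$ such that, for $T>1$ and $0<r\le T$,
\begin{equation}\label{eq:scaling}
 \bigl|\lambda_T(r)-\sqrt r\,\Lambda(1-r/T)\bigr|\le2,\qquad
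 \lambda_T(r)\le\sqrt{8r},\qquad a_T(r)\le\sqrt{8/r}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:compare}, $I_\beta$ converges to a limit $I_\infty$, and $|I_\beta-I_\infty|\le2/\beta$. Set $\Lambda(s)=I_\infty(s)/\sqrt{1-s}$. The first bound in \eqref{eq:scaling} follows, and $\Lambda(0)=1$ by Lemma~\ref{lem:elementary}(i). Further,
\[
 \Lambda(s)=\lim_{r\to\infty}\frac{\lambda_{r/(1-s)}(r)}{\sqrt r},
\]
which is nondecreasing in $s$ by Proposition~\ref{prop:compare}.

Let $\beta_0=\sqrt{2/(1-s)}$. For $\beta\le\beta_0$, we have $I_\beta(s)\le\beta_0(1-s)$. For $\beta>\beta_0$, \eqref{eq:compare} gives $I_\beta(s)\le\beta_0(1-s)+2/\beta_0$. In both cases $I_\beta(s)\le\sqrt{8(1-s)}$, which is the second bound and gives $\Lambda\le\sqrt8$. The third bound follows from $ra_T(r)\le\lambda_T(r)$.
\end{proof}

We define
\[
 \kappa=\tfrac12\lim_{s\to1}\Lambda(s).
\]
The next lemma is a scale-invariant form of the moment induction in \cite{ACprop,Lopatto}.

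\begin{lemma}\label{lem:bounds}
For every $j\ge0$, there is $K_j$ such that, for all $T>1$ and $r\in J$,
\[
 |\partial_x^jB(r,\cdot)|\le K_jr^{-j/2},\qquad|a_T^{(j)}(r)|\le K_jr^{-1/2-j}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: Spatial derivatives.}
On $t\in[\frac12,1]$, the function $\hat B(t,y)=B(rt,\sqrt r\,y)$ solves $\hat B_t=\frac12\hat B_{yy}+\hat a\hat B\hat B_y$. Here $|\hat B|\le1$, and $0\le\hat a\le4$ by \eqref{eq:scaling}. Duhamel's formula and the gradient bound for the heat semigroup bound the derivatives of $\hat B$ successively, on shrinking time intervals ending at $1$. This proves the first claim.

\emph{Step 2: Second moments.}
Write $u_j=\partial_x^ju$ and $e_j=\av{u_j^2}$. We claim that $e_j(r)\le K_jr^{2-j}/T$ on $J$ for all $j\ge2$. For $j=2$, this is \eqref{eq:marginal}. We have
\begin{equation}\label{eq:Tuj}
 \cT u_j=\frac a2\sum_{i=1}^{j-1}\binom jiu_{i+1}u_{j-i+1}.
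\end{equation}
By Step~1 and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:energy}
 e_j'+e_{j+1}=2\av{u_j\cT u_j}\le\frac Kr\sum_{i=2}^jr^{i-j}e_i.
\end{equation}
Assume the claim up to order $j$. If $r\ge2r_*$, then integrating \eqref{eq:energy} over $[r/2,r]$ gives a point $r'\in[r/2,r]$ with $e_{j+1}(r')\le Kr^{1-j}/T$. If $r<2r_*$, then $1<r<4$, and $r'=r_*$ has the same property because $|u_{j+1}|\le KC$ at level $r_*$. Gronwall's inequality on $[r',r]$, applied to \eqref{eq:energy} with $j+1$ in place of $j$, completes the induction.

\emph{Step 3: Derivatives of $a$.}
Give a monomial $F=u_{j_1}\cdots u_{j_n}$, with $n\ge2$ and all $j_i\ge2$, the weight $w=\sum_i(j_i-1)/2$. By Steps~1 and~2, $|\av F_r|\le Kr^{1-w}/T$. By \eqref{eq:rules} and \eqref{eq:Tuj},
\[
 \partial_r\av F=\av{F_0}+a\av{F_1},
\]
where $F_0$ and $F_1$ are combinations of such monomials of weights $w+1$ and $w+\frac12$. Suppose that the bound on $a^{(i)}$ holds for all $i<j$. Then, for $i\le j$, the $i$-th derivative of every moment of weight $w$ is $O(r^{1-w-i}/T)$. Lemma~\ref{lem:elementary}(i) gives
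\[
 \av{C^3}_r\ge\frac{\av{C^2}_r^2}{\av C_r}=\frac1{T\lambda(r)}\ge\frac1{T\sqrt{8r}}.
\]
Differentiating the quotient in \eqref{eq:marginal} $j$ times now gives the bound on $a^{(j)}$. The case $j=0$ is \eqref{eq:scaling}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each regime, we show that a rescaling of $\lambda_T$ converges. Lemma~\ref{lem:bounds} and the Arzel\`a--Ascoli theorem then give convergence of all derivatives.

For (a), $r_*$ is nondecreasing in $T$ and has a limit $r_\infty\in(1,2]$. The functions $\lambda_T(r)\le r$ are nondecreasing in $T$, so they have a limit $\lambda_\infty(r)$. Hence $a_T\to a_\infty=\lambda_\infty'$ smoothly on compact subsets of $[r_\infty,\infty)$. Since $|a_T'|\le K$ on $J$, we also have $1-c_\beta=a_T(r_*)\to a_\infty(r_\infty)$.

For (b), we have $I_\beta\to I_\infty$, and Lemma~\ref{lem:bounds} gives $|\beta\alpha_\beta^{(j)}(s)|\le K_j(1-s)^{-1/2-j}$ on $[0,q_\beta)$. Thus $\beta\alpha_\beta\to-I_\infty'$ smoothly on compact subsets of $[0,1)$. The limit is $\gamma$, by the vague convergence recalled in the introduction. Since $I_\infty$ is continuous and $I_\infty(1)=0$, we get $I_\infty(s)=\int_s^1\gamma$. The stated bound is $|I_\beta-I_\infty|\le2/\beta$.

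For (c), consider sequences with
\begin{equation}\label{eq:window}
 \ell_n\to\infty,\qquad T_n/\ell_n\to\infty.
\end{equation}
By \eqref{eq:scaling}, $\lambda_{T_n}(\ell_nr)/\sqrt{\ell_n}\to2\kappa\sqrt r$ for every $r>0$. Therefore
\begin{equation}\label{eq:a-hat}
 \hat a_n(r)=\sqrt{\ell_n}\,a_{T_n}(\ell_nr)\longrightarrow\kappa r^{-1/2}
\end{equation}
smoothly on compact subsets of $(0,\infty)$. Take $\ell_n=T_n(1-s_n)$ and $r=1$. Since $\rho_\beta(s)=-Ta_T'(T(1-s))$, this proves (c).

The asymptotics of $\gamma$ and $a_\infty$ follow from (a)--(c) by letting $\beta$ grow sufficiently fast along any sequence $s_n\to1$ or $r_n\to\infty$. In particular, the nonincreasing function $a_\infty$ is positive, and $a_\infty\le2-\sqrt2$ by Proposition~\ref{prop:input}(i).
\end{proof}

We turn to the law of the field. For $r\in[r_*,T)$, set
\[
 \Pi_{T,r}(y)=\frac T{\sqrt r}\,p(r,\sqrt r\,y),\qquad B_{T,r}(y)=B(r,\sqrt r\,y).
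\]

\begin{lemma}\label{lem:tight}
For $16\le r<T$,
\[
 \int_\R\Pi_{T,r}\,(1-B_{T,r}^2)\dd y=1,\qquad
 \int_\R\Pi_{T,r}\,\e^{-3|y|}\dd y\le K,\qquad
 1-B_{T,r}(y)^2\le K\e^{-4|y|}.
\]
\end{lemma}

\begin{proof}
The identity is \eqref{eq:marginal}. By Lemma~\ref{lem:bounds}, $|B_{T,r}|\le\frac12$ on $[-\delta,\delta]$ for an absolute constant $\delta>0$, so $\int_{-\delta}^\delta\Pi_{T,r}\le\frac43$. The function $p\,\e^{-au}$ is nonincreasing in $|x|$, and $a(r)u(r,\sqrt r\,y)$ is $\sqrt8$-Lipschitz in $y$. Hence $\Pi_{T,r}(y)\le K\e^{\sqrt8|y|}$ for $|y|\ge\delta$, which gives the second claim.

On $x\ge0$, $B$ is a supersolution of the heat equation and vanishes at $x=0$. So for $y\ge0$ and a standard Gaussian variable $\xi$,
\[
 1-B_{T,r}(y)\le1-\E\tanh\bigl(\sqrt r(y+\xi)\bigr)\le2\,\P(\xi\le-y/2)+2\e^{-\sqrt r\,y}.
\]
This gives the third claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
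\emph{Step 1: The eigenvalue problem.}
The solution of \eqref{eq:selfsimilar} is self-similar by uniqueness, and it is smooth for $r>0$ by Step~1 of the proof of Lemma~\ref{lem:bounds}. The function $U_c$ is nonnegative, even, convex, and $1$-Lipschitz, and $U_c''$ is bounded. Conjugation by $\e^{\Theta_c/2}$ turns $-\frac12(\partial_y^2+\Theta_c'\partial_y)$ into the Schr\"odinger operator
\[
 -\tfrac12\partial_y^2+\tfrac18\Theta_c'^2+\tfrac14\Theta_c'',
\]
whose potential is at least $y^2/8$. Its spectrum consists of simple eigenvalues $0<\nu_0<\nu_1<\cdots$, and its eigenfunctions $\Omega_j$ decay faster than any exponential. The functions $\psi_j=\e^{-\Theta_c/2}\Omega_j$ satisfy $(\e^{\Theta_c}\psi_j')'=-2\nu_j\e^{\Theta_c}\psi_j$. Consequently, $|\psi_j|+|\psi_j'|\le K_j(1+|y|)\e^{-\Theta_c/2}$. The function $\psi_0$ is even, and we take it positive, so that $\psi_0'<0$ on $(0,\infty)$.

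We claim that $\nu_0(c)$ is strictly increasing. For smooth even convex initial data and bounded coefficients $a\le\tilde a$, the difference $D=\tilde B-B$ solves
\[
 D_r=\tfrac12D_{xx}+\tilde a\tilde BD_x+\tilde aCD+(\tilde a-a)BC,
\]
so $D\ge0$ for $x\ge0$. By approximation, $U_{\tilde c}'\ge U_c'\ge U_0'>0$ on $(0,\infty)$ whenever $\tilde c>c$. Thus $\Theta_{\tilde c}'>\Theta_c'$ there, and
\[
 -\tfrac12(\psi_0''+\Theta_{\tilde c}'\psi_0')>\nu_0(c)\psi_0\qquad\text{for }y\ne0.
\]
Multiply by $\e^{\Theta_{\tilde c}}$ times the ground state for $\tilde c$, and integrate by parts. The integrals converge and the boundary terms vanish, because $\Theta_{\tilde c}-\Theta_c$ grows at most linearly. We obtain $\nu_0(\tilde c)>\nu_0(c)$.

\emph{Step 2: Identification of the limit.}
From now on $c=\kappa$. Take sequences as in \eqref{eq:window}, and consider the rescaled solution $\ell_n^{-1/2}u(\ell_nr,\sqrt{\ell_n}\,x)$. Its coefficient $\hat a_n$ converges to $\kappa r^{-1/2}$ in $L^1$ on bounded intervals, by \eqref{eq:a-hat} and \eqref{eq:scaling}. Its initial value converges uniformly to $|x|$. By \eqref{eq:L1} and convexity, its derivative $\hat B_n(r,x)$ converges locally uniformly in $x$ to $U_\kappa'(x/\sqrt r)$ for each $r>0$.

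Let $\varpi_{n,r}$ be $T_n/\ell_n$ times the law of $X_{\ell_nr}/\sqrt{\ell_n}$. It has density $\sqrt r\,\Pi_{T_n,\ell_nr}(x/\sqrt r)$. The function $F_j(r,x)=r^{-\nu_j}\psi_j(x/\sqrt r)$ is annihilated by
\[
 \partial_r-\tfrac12\partial_x^2-\kappa r^{-1/2}U_\kappa'(x/\sqrt r)\,\partial_x.
\]
Hence \eqref{eq:ito} gives
\[
 \partial_r\int F_j\dd\varpi_{n,r}=\int\bigl(\kappa r^{-1/2}U_\kappa'(x/\sqrt r)-\hat a_n\hat B_n\bigr)\partial_xF_j\dd\varpi_{n,r}.
\]
By Lemma~\ref{lem:tight} and the decay of $\psi_j'$, the right side tends to zero boundedly on compact subsets of $(0,\infty)$. With $M_{n,j}(r)=\int\Pi_{T_n,\ell_nr}\,\psi_j\dd y$, we conclude that
\begin{equation}\label{eq:modes}
 r^{1-\nu_j}M_{n,j}(r)-M_{n,j}(1)\longrightarrow0\qquad\text{for every }r>0.
\end{equation}

Lemma~\ref{lem:tight} shows that $|M_{n,j}(r)|\le K_j$ for large $n$, with $K_j$ independent of $r$. It also shows that $\Pi_{T,r}$ gives mass at least $\frac12$ to a fixed compact interval, so that $M_{n,0}(r)\ge1/K$. By \eqref{eq:modes}, $r^{1-\nu_0}$ is bounded on $(0,\infty)$. Therefore $\nu_0(\kappa)=1$, and Step~1 gives uniqueness. For $j\ge1$, letting $r\to\infty$ in \eqref{eq:modes} gives $M_{n,j}(1)\to0$.

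Let $\varpi$ be a vague limit point of $\varpi_{n,1}$. The finite measure $\e^{-\Theta_\kappa/2}\varpi$ annihilates $\Omega_j$ for all $j\ge1$. The eigenfunction expansion of a smooth compactly supported function converges in $H^1(\R)$, and hence uniformly. It follows that $\e^{-\Theta_\kappa/2}\varpi$ is a multiple of $\Omega_0\dd y$. By Lemma~\ref{lem:tight}, $\int(1-U_\kappa'^2)\dd\varpi=1$, so $\varpi=\Pi\dd y$. Applying this with $\ell_nr$ in place of $\ell_n$, we get the vague convergence
\begin{equation}\label{eq:vague}
 \varpi_{n,r}\longrightarrow\varpi_r=\sqrt r\,\Pi(x/\sqrt r)\dd x\qquad\text{for every }r>0.
\end{equation}

\emph{Step 3: The pseudogap.}
Let $x_n\to\infty$ with $x_n/\beta_n\to0$. Put $\ell_n=x_n^2$ and $r_n=r_*(T_n)/\ell_n$, so that $r_n\to0$. Between the levels $1$ and $r_n$, the rescaled diffusion differs from a Brownian motion by at most $\int_0^1\hat a_n\le\sqrt8$. Together with Lemma~\ref{lem:tight} at level $\ell_n$, this shows that $\varpi_{n,r}$ is bounded on compact sets, uniformly in $n$ and $r\in[r_n,1]$. Together with \eqref{eq:vague}, it also shows that $\varpi_{n,r_n}([-5,5])$ is bounded away from zero. For $f\in C_c^\infty(\R)$ and $r_n\le\delta\le1$, \eqref{eq:ito} now gives
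\[
 \Bigl|\int f\dd\varpi_{n,\delta}-\int f\dd\varpi_{n,r_n}\Bigr|
 \le K_f\int_0^\delta\bigl(1+\sqrt{8/r}\bigr)\dd r\le7K_f\sqrt\delta.
\]
By \eqref{eq:vague}, $\varpi_\delta$ therefore converges vaguely as $\delta\to0$ to a nonzero, locally finite measure $\varpi_0$, and $\varpi_{n,r_n}\to\varpi_0$.

The scaling relation $\varpi_{\theta^2\delta}(\theta E)=\theta^2\varpi_\delta(E)$, valid for $\theta>0$, passes to the limit. Since $\varpi_0$ is even, we get $\varpi_0=\eta|x|\dd x$ for some $\eta\in(0,\infty)$. Moreover,
\[
 \eta=\lim_{\delta\to0}\varpi_\delta([-1,1])=\lim_{y\to\infty}y^{-2}\int_{-y}^y\Pi.
\]

It remains to obtain pointwise convergence. The measure $\varpi_{n,r_n}$ has density $\beta_n^2p_{\beta_n}(x_nx)/x_n$. By \eqref{eq:logconcave}, the function
\[
 g_n(x)=\frac{\beta_n^2\,p_{\beta_n}(x_nx)}{x_n\,(1+\e^{-2x_nx})}
\]
is log-concave on $(0,\infty)$. Its integrals over compact subintervals converge to those of $\eta x$. By unimodality, $g_n(x)$ is at least the smaller of its averages over short intervals to the left and right of $x$, so $\liminf g_n(x)\ge\eta x$ for every $x>0$. If $\limsup g_n(1)>\eta$, then log-concavity on $[1,1+\delta]$ would make the integral of $g_n$ over this interval too large for small $\delta$. Hence $g_n(1)\to\eta$, that is, $\beta_n^2p_{\beta_n}(x_n)\sim\eta x_n$. Since $p_\beta$ is even, the theorem follows.
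\end{proof}

\end{document}
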